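\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defnintro}[thmintro]{Definition}

\title{Non-amenable Noetherian $\K$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, over every field, a finitely generated Noetherian algebra that is not amenable. It is a simple hereditary domain, and it contains two elements $y,z$ such that $\dim(W+yW+zW)\geq 2\dim W$ for every finite-dimensional subspace $W$ of every module. The Noetherian property comes from a small cancellation condition on the bimodule of differentials, which is unaffected by extension of the ground field. The construction therefore applies to uncountable fields such as $\C$.
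\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Von Neumann \cite{vN} introduced amenable groups in order to locate the source of the Banach--Tarski paradox, and F\o lner \cite{Fol} showed that they are exactly the groups with almost invariant finite subsets. If finite subsets are replaced by finite-dimensional subspaces, one arrives at the notion of amenability for algebras studied by Elek \cite{Elek03}.

\begin{defnintro}
Let $\cA$ be an algebra over a field $\K$. A left $\cA$-module is \emph{amenable} if, for every finite set $\mathcal F\subset\cA$ and every $\varepsilon>0$, it has a nonzero finite-dimensional subspace $W$ with
\[
 \dim(W+aW)\leq(1+\varepsilon)\dim W\qquad\text{for all } a\in\mathcal F .
\]
The algebra $\cA$ is \emph{left algebraically amenable} if its left regular module is amenable. The right-hand notions are defined symmetrically.
\end{defnintro}

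Ara, Li, Lled\'o and Wu \cite{ALLW} proved that every basis of a non-amenable algebra admits a paradoxical decomposition. They also asked how far this linear paradox is reflected in ring theory. For Leavitt path algebras of finite graphs and for translation algebras they found that it amounts to proper infiniteness. The free algebra is not properly infinite, but it shows its paradox in a weaker way, through infinite direct sums of one-sided ideals. A Noetherian algebra has no such sums, so it is natural to ask whether a finitely generated Noetherian algebra must be amenable.

There is good evidence for a positive answer. A connected graded Noetherian algebra has subexponential growth, by a theorem of Stephenson and Zhang \cite{SZ}, and is therefore amenable \cite[Proposition~3.1]{Elek03}. The same then holds for algebras with a connected filtration whose associated graded algebra is Noetherian. Noetherian group algebras can have exponential growth, but they too are amenable. This follows from work of Bartholdi and Kielak \cite{Bar08,Bar19}; see Kropholler and Lorensen \cite{KL}. On the other side, Elek showed that the free skew field is not amenable \cite{Elek06,Elek17}. It is trivially Noetherian, but it is not finitely generated as an algebra.

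Our main result says that the answer is negative over every field, and that the failure can be as strong as possible.

\begin{thmintro}[cf., Theorem~\ref{thm:main} and Corollary~\ref{cor:paradox}]\label{thm:intro}
For every field $\K$ there is a finitely generated $\K$-algebra $\cA$ with the following properties.
\begin{enumerate}
\item $\cA$ is a simple domain, Noetherian and hereditary on both sides, and it remains so after any extension of $\K$.
\item There are $y,z\in\cA$ such that
\[
 \dim(W+yW+zW)\geq2\dim W
\]
for every finite-dimensional subspace $W$ of every left $\cA$-module, and likewise for right modules.
\end{enumerate}
In particular, $\cA$ is neither left nor right algebraically amenable, and it has no amenable modules at all.
\end{thmintro}

For $\K=\C$, the properties in (1) are those of the first Weyl algebra. The inequality in (2) is, up to an additive constant, the isoperimetric inequality of the free algebra on two generators. The paradox becomes visible in ring theory after one takes a tensor product.

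\begin{thmintro}[cf., Corollary~\ref{cor:tensor}]
For the algebra $\cA$ of Theorem~\ref{thm:intro}, the algebra $\cA\otimes_\K\cA^{\mathrm{op}}$ contains a free left ideal of infinite rank.
\end{thmintro}

Rogalski \cite{Rog} found finitely generated Noetherian algebras whose tensor product is not Noetherian. In our example even finite Goldie dimension is lost.

The main difficulty lies with uncountable fields. Over a countable field one may look for a skew field $D$ with an automorphism $\sigma$ such that $D[t^{\pm1};\sigma]$ is finitely generated, and this ring is Noetherian for free. Over an uncountable field, a division subalgebra of a finitely generated algebra is algebraic \cite{Ami}, so this is not possible. Nor can one simply extend scalars, since Resco and Small \cite{RS} showed that doing so can destroy the Noetherian property (see \cite{Bell,Gre} for more on this phenomenon). We do extend scalars from the prime field, and we control the result by a new criterion. It is stated in terms of the bimodule $\Omega_\cB$ of noncommutative differentials. A presentation of $\Omega_\cB$ is called \emph{expanding} if, in all coefficient modules, the $n$-th relation multiplies the rank of a tensor by at least $n$, and different relations cannot cancel this gain (cf., Definition~\ref{def:expanding}).

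\begin{thmintro}[cf., Theorem~\ref{thm:criterion}]
Let $\cB$ be an algebra over a field $k$ such that $\cB\otimes_k\K$ is a Noetherian domain for every finitely generated field extension $\K/k$. If $\Omega_\cB$ has an expanding presentation, then $\cB\otimes_k\K$ is a hereditary Noetherian domain for every field extension $\K/k$.
\end{thmintro}

We verify this condition by means of the isoperimetric inequality for the free skew field. Thus non-amenability is also what we use to prove that $\cA$ is Noetherian.

Several ideas are borrowed. Encoding countably many elements in finitely many by amalgamation goes back to Higman, Neumann and Neumann \cite{HNN}, and to Cohn \cite{Cohn95} for skew fields. Expanding presentations are modelled on small cancellation theory and on Lyndon's identity theorem \cite{Lyn}. The use of universal derivations to recognise universal fields of fractions is due to Bergman and Dicks \cite{BD}; see also Schofield \cite{Sch}. The obstruction class in Section~\ref{sec:criterion} is a form of the Atiyah class for connections in the sense of Cuntz and Quillen \cite{CQ}.

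\medskip
\paragraph{\bf Contents:}
Section~\ref{sec:free} collects facts on skew fields and proves two inequalities for modules over the free skew field. Section~\ref{sec:criterion} contains the Noetherian criterion. In Section~\ref{sec:construction} we build an algebra over the prime field to which the criterion applies. The main results are deduced in Section~\ref{sec:main}.

\medskip
\paragraph{\bf Notations:}
Algebras are unital, and Noetherian means left and right Noetherian. Outside Section~\ref{sec:criterion}, $k$ is a prime field, and skew fields are $k$-algebras. Unadorned tensor products are over $k$, and $\cB_\K=\cB\otimes\K$ for a field extension $\K/k$. The ground field acts centrally on all bimodules, and derivations are linear over it. The \emph{left} and \emph{right supports} of $\eta\in N\otimes_\K L$ are the smallest subspaces $X\subset N$ and $Y\subset L$ with $\eta\in X\otimes_\K Y$. Their common dimension is the \emph{rank} $\rk\eta$.

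\section{Free skew fields and their modules}\label{sec:free}

\subsection{Universal fields of fractions}

We use the following facts from \cite[Chapter~5]{Cohn95} and \cite[Chapter~7]{Cohn06}. A \emph{fir} is a ring in which every one-sided ideal is free of unique rank. Free algebras are firs. So are $C*_kk[w]$, for a skew field $C$, and the coproduct $D_1*_GD_2$ of two skew fields over a common skew subfield. A square matrix is \emph{full} if it does not factor through a smaller size. The universal localization of a fir $R$ at all full matrices is a skew field $\cU(R)$, which contains $R$ and is generated by it as a skew field. We write
\[
 C\circ k(w)=\cU(C*_kk[w]),\qquad D_1\circ_GD_2=\cU(D_1*_GD_2),
\]
and call $\cU(k\langle Y\rangle)$ the \emph{free skew field} on the set $Y$.

For an algebra $\cB$ let $\Omega_\cB$ be the kernel of the multiplication map $\cB\otimes\cB\to\cB$. The map $db=b\otimes1-1\otimes b$ is the universal derivation of $\cB$. Derivations $\delta\colon\cB\to M$ correspond to homomorphisms $b\mapsto(b,\delta b)$ into the square-zero extension $\cB\ltimes M$. A matrix over $\cB\ltimes M$ is invertible as soon as its image over $\cB$ is. Hence a derivation with values in a bimodule over a universal localization of $\cB$ extends uniquely to that localization. In particular, if $U$ is the free skew field on $Y$, then $\Omega_U$ is the free bimodule on $\{dy:y\in Y\}$.

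We call a skew field $D$ \emph{absolute} if $D\otimes k'$ is a skew field for every finite Galois extension $k'/k$. Since $D\otimes k'$ is finite-dimensional over $D$, it is enough that it be a domain. So skew subfields and directed unions of absolute skew fields are absolute.

\begin{lemma}\label{lem:absolute}
\begin{enumerate}
\item Free skew fields are absolute. If $D_1$ and $D_2$ are absolute, then so is $D_1\circ_GD_2$.
\item Let $D$ be absolute, let $\sigma$ be a $k$-automorphism of $D$, and let $\cB$ be $D$ or $D[t^{\pm1};\sigma]$. Then $\cB_\K$ is a left and right Ore domain for every $\K/k$, and it is Noetherian if $\K/k$ is finitely generated. The quotient skew field of $\cB$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R$ be $k\langle Y\rangle$ or $D_1*_GD_2$. In both cases $R'=R\otimes k'$ is a fir. Let $T$ be a full matrix over $R'$, and let $\widetilde T$ be the matrix over $R$ obtained from it by restriction of scalars. Over $R'$, the matrix $\widetilde T$ is conjugate to the diagonal sum of the Galois conjugates of $T$. This sum is invertible over $\cU(R')$, so $\widetilde T$ is full. Thus $\widetilde T$ is invertible over $\cU(R)$, which means that $T$ is invertible over $\cU(R)\otimes k'$. We obtain a homomorphism $\cU(R')\to\cU(R)\otimes k'$. Its image is a skew field containing $R$ and $k'$, so it is surjective.

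(2) As $k$ is perfect, $D\otimes\bar k$ is a skew field. A domain over an algebraically closed field remains a domain under field extension, as one sees by specializing a relation $uv=0$ with the Nullstellensatz. Hence $D_\K$ and $D_\K[t^{\pm1};\sigma]$ are domains. For finitely generated $\K$ they are Noetherian by Hilbert's basis theorem and localization. In general they are directed unions of Noetherian domains, and hence Ore. Finally, if $Q$ is the quotient skew field of $\cB$, then $Q\otimes k'$ is an Ore localization of the domain $\cB\otimes k'$.
\end{proof}

The next lemma detects free elements by a derivation. It rests on a result that goes back to \cite{BD}, which we quote from Krause and \v S\v tov\'\i\v cek \cite[Theorem~6.1]{KS}: \emph{if $R$ is a hereditary ring and $R\to G$ is a ring epimorphism with $\Tor^R_1(G,G)=0$, then $G$ is the universal localization of $R$ at a set of maps between finitely generated projective modules.}

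\begin{lemma}\label{lem:free-element}
Let $C\subset E$ be skew fields and $u\in E$. Suppose that there is a derivation $\delta\colon E\to M$ which vanishes on $C$ and for which the map
\[
 E\otimes E\to M,\qquad a\otimes b\mapsto a\,\delta(u)\,b,
\]
is injective. Then there is an embedding $C\circ k(w)\to E$ that fixes $C$ and sends $w$ to $u$.
\end{lemma}

\begin{proof}
Put $R=C*_kk[w]$, and let $G$ be the skew subfield generated by $C$ and $u$. The map $R\to G$ with $w\mapsto u$ is a ring epimorphism. As a tensor ring over $C$, the ring $R$ has the bimodule resolution
\[
 0\to R\otimes R\to R\otimes_CR\to R\to0 .
\]
So $\Tor_1^R(G,G)$ is the kernel of the map $G\otimes G\to G\otimes_CG$ given by $a\otimes b\mapsto au\otimes b-a\otimes ub$. Following this map by $a\otimes b\mapsto\delta(a)b$ gives $a\otimes b\mapsto a\,\delta(u)\,b$. Hence the kernel is zero.

By the quoted result, $G$ is a universal localization of $R$ at a set of matrices. These become invertible over a skew field, so they are square and full. This gives a homomorphism $G\to\cU(R)$ over $R$, which is necessarily an isomorphism.
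\end{proof}

\subsection{Two inequalities}

In this subsection $U$ is the free skew field on a set $Y$, and $\K/k$ is any field extension. The first inequality is a quantitative form, valid for all modules, of Elek's theorem that $U$ is not amenable \cite[Theorem~4]{Elek17}.

\begin{proposition}\label{pro:doubling}
Let $y_1,\dots,y_n\in Y$ be distinct, let $N$ be a right $U_\K$-module, and let $W\subset N$ be a finite-dimensional $\K$-subspace. Then
\[
 \dim_\K(W+Wy_1+\dots+Wy_n)\geq n\dim_\K W .
\]
The same holds for left modules.
\end{proposition}

\begin{proof}
The elements $dy_1,\dots,dy_n$ freely generate a sub-bimodule of $U\otimes U$. Applying the exact functor $N\otimes_U-$, we get an injective map
\begin{equation}\label{eq:injection}
 (N\otimes U)^n\to N\otimes U,\qquad (v_l\otimes u_l)_l\mapsto\sum_l(v_ly_l\otimes u_l-v_l\otimes y_lu_l).
\end{equation}
It is $\K$-linear and right $U$-linear. It sends $(W\otimes U)^n$ into $W'\otimes U$, where $W'=W+\sum_lWy_l$. These are free right $U_\K$-modules of ranks $n\dim_\K W$ and $\dim_\K W'$. Since $U_\K$ is an Ore domain, the first rank is at most the second. Left modules are treated symmetrically.
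\end{proof}

For a right module $N$, a left module $L$ and algebra elements $b,c$, we write $\eta\mapsto\eta\langle b,c\rangle$ for the linear map on $N\otimes_\K L$ with $v\otimes u\mapsto vb\otimes cu$. It does not increase rank.

\begin{proposition}\label{pro:rank}
Let $N$ be a right and $L$ a left $U_\K$-module. Let $Y_1,\dots,Y_m$ be pairwise disjoint finite subsets of $Y$, and let $\eta_1,\dots,\eta_m\in N\otimes_\K L$. Then
\[
 \rk\Big(\sum_{i=1}^m\sum_{g\in Y_i}\eta_i\langle g,g\rangle\Big)\geq\sum_{i=1}^m(|Y_i|-2)\rk\eta_i .
\]
\end{proposition}

\begin{proof}
Write $\eta_i=\sum_{a=1}^{r_i}v_{ia}\otimes u_{ia}$ with $r_i=\rk\eta_i$. Put $r=\sum_ir_i$, $n=\sum_i|Y_i|$ and $\ell=\sum_i|Y_i|r_i$. The tensor in question is the sum of the $\ell$ simple tensors $v_{ia}g\otimes gu_{ia}$ with $g\in Y_i$.

Let $W$ be the span of all the $v_{ia}$. Consider the map $W^n\to N$ given by $(w_g)\mapsto\sum_gw_gg$, where $g$ runs over $\bigcup_iY_i$. By Proposition~\ref{pro:doubling} its image has dimension at least $(n-1)\dim W$, so its kernel has dimension at most $\dim W\leq r$. For each fixed $i$ the vectors $v_{ia}$ are linearly independent. Hence the space of linear relations among the $\ell$ vectors $v_{ia}g$ embeds in this kernel, and these vectors span a space of dimension at least $\ell-r$. The same is true of the vectors $gu_{ia}$. Sylvester's rank inequality now bounds the rank of the sum from below by $2(\ell-r)-\ell=\ell-2r$.
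\end{proof}

\section{Expanding presentations and the Noetherian property}\label{sec:criterion}

In this section $k$ is any field and $\cB$ is a $k$-algebra. We consider exact sequences of $\cB$-bimodules
\begin{equation}\label{eq:presentation}
 P_1\xrightarrow{\ \rho\ }P_0\longrightarrow\Omega_\cB\longrightarrow0,
\end{equation}
where $P_0$ is free on a finite set $\{e_\nu\}_{\nu\in\Lambda}$ and $P_1$ is free on $\{f_n\}_{n\geq1}$. Given a field extension $\K/k$, a right $\cB_\K$-module $N$ and a left $\cB_\K$-module $L$, we extend scalars to $\K$ and tensor with $N$ and $L$ on the two sides. This gives a map
\[
 \rho_{N,L}\colon\bigoplus_{n\geq1}N\otimes_\K L\longrightarrow\bigoplus_{\nu\in\Lambda}N\otimes_\K L .
\]
Explicitly, a term $b\,e_\nu c$ of $\rho(f_n)$ contributes $\xi_n\langle b,c\rangle$ to the $\nu$-th component of $\rho_{N,L}(\xi)$.

\begin{definition}\label{def:expanding}
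The presentation \eqref{eq:presentation} is \emph{expanding} if, for all $\K$, $N$, $L$ and all $\xi=(\xi_n)$,
\begin{equation}\label{eq:expanding}
 \sum_{\nu\in\Lambda}\rk\big(\rho_{N,L}(\xi)_\nu\big)\geq\sum_{n\geq1}n\rk\xi_n .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:criterion}
Suppose that $\cB_\K$ is a Noetherian domain for every finitely generated field extension $\K/k$, and that $\Omega_\cB$ has an expanding presentation. Let $\K/k$ be any field extension and put $R=\cB_\K$. Then $R$ is a hereditary Noetherian domain, and $R/aR$ and $R/Ra$ have finite length for every nonzero $a\in R$.
\end{theorem}

\begin{proof}
The hypotheses are left-right symmetric, so we only treat right ideals. The ring $R$ is a directed union of Noetherian domains, and so it is an Ore domain. Let $Q$ be its quotient skew field. We write $\Omega$, $P_0$, $P_1$ for the scalar extensions to $\K$ of the bimodules in \eqref{eq:presentation}. Thus $\Omega$ is the kernel of $R\otimes_\K R\to R$.

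\smallskip
\emph{Step 1: Finitely generated right ideals are projective.}
By \eqref{eq:expanding}, every map $\rho_{N,L}$ is injective. Taking $N=L=R$ shows that
\[
 0\to P_1\to P_0\to R\otimes_\K R\to R\to0
\]
is a free bimodule resolution. It splits on either side, so $\Tor_2^R(N,L)=\ker\rho_{N,L}=0$ for all $N$ and $L$. Hence all right ideals are flat. If $\K/k$ is finitely generated, they are also finitely presented, and therefore projective. For general $\K$, a finitely generated right ideal is obtained by scalar extension from a finitely generated subfield, so it is projective too.

\smallskip
Now fix $a\neq0$ and a chain of finitely generated proper right ideals
\[
 aR=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_r .
\]
We will bound $r$ in terms of $a$ alone. This implies that every right ideal containing $a$ is finitely generated and that $R/aR$ has finite length. Together with Step 1, it proves the theorem.

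Put $I_q^*=\{v\in Q:vI_q\subset R\}$. These are left $R$-modules which decrease with $q$, and $I_0^*=Ra^{-1}$. By the dual basis lemma, $1\in I_qI_q^*$. Define
\[
 N_p=R/I_p,\qquad L_q=I_0^*/I_q^*,
\]
and let $\bar1\in N_p$ and $\bar a^{-1}\in L_q$ be the classes of $1$ and $a^{-1}$. Consider
\[
 \theta_{p,q}=\bar1\otimes da\otimes\bar a^{-1}\in N_p\otimes_R\Omega\otimes_RL_q .
\]

\emph{Step 2: $\theta_{p,q}=0$ if and only if $p\geq q$.}
We identify $N_p\otimes_R\Omega$ with the kernel of $N_p\otimes_\K R\to N_p$. The map
\[
 \alpha\colon I_p\to N_p\otimes_R\Omega,\qquad u\mapsto\bar1\otimes du,
\]
then becomes $u\mapsto-\bar1\otimes u$. It is right $R$-linear and injective. Its cokernel is $(N_p/\K\bar1)\otimes_\K R$, which is free, so $\alpha$ is split injective. Therefore $\theta_{p,q}=0$ if and only if $a\otimes\bar a^{-1}=0$ in $I_p\otimes_RL_q$.

Since $I_p$ is flat, multiplication in $Q$ identifies $I_p\otimes_RL_q$ with $I_pI_0^*/I_pI_q^*$. It sends $a\otimes\bar a^{-1}$ to the class of $1$. So $\theta_{p,q}=0$ if and only if $1\in I_pI_q^*$. If $p\geq q$, then $1\in I_qI_q^*\subset I_pI_q^*$. Conversely, $1\in I_pI_q^*$ gives $I_q\subset I_pI_q^*I_q\subset I_p$, that is, $p\geq q$.

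\smallskip
\emph{Step 3: Witnesses of bounded size.}
Choose a lift $\tau\in P_0$ of $da$, and write it as a sum of $s$ terms $b\,e_\nu c$. Let $V\subset R$ be a finite-dimensional subspace that contains $1$ and all the coefficients $b,c$ occurring in $\tau$ and in $\rho(f_1),\dots,\rho(f_s)$. Both $s$ and $V$ are independent of the chain. Put
\[
 \tau_{p,q}=\bar1\otimes\tau\otimes\bar a^{-1}\in\bigoplus_{\nu\in\Lambda}N_p\otimes_\K L_q ,
\]
and abbreviate all the maps $\rho_{N_p,L_q}$ to $\rho$. By Step 2, $\tau_{p,q}$ lies in the image of $\rho$ if and only if $p\geq q$.

For $p\geq q$ let $\xi^{p,q}$ be the unique element with $\rho(\xi^{p,q})=\tau_{p,q}$. By \eqref{eq:expanding},
\[
 \xi_n^{p,q}=0\quad\text{for } n>s,\qquad\text{and}\qquad\sum_n\rk\xi_n^{p,q}\leq s .
\]
Let $X'_{p,q}\subset N_p$ be spanned by $\bar1$ and the left supports of the $\xi_n^{p,q}$. Let $Y'_{p,q}\subset L_q$ be spanned by $\bar a^{-1}$ and their right supports. Put
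\[
 X_{p,q}=X'_{p,q}V,\qquad Y_{p,q}=VY'_{p,q},\qquad \phi(p,q)=\dim X_{p,q}+\dim Y_{p,q}.
\]
Then $\phi(p,q)\leq2(s+1)\dim V$.

Suppose that $p'\geq p\geq q\geq q'$. By uniqueness, the natural maps $N_p\to N_{p'}$ and $L_q\to L_{q'}$ carry $\xi^{p,q}$ to $\xi^{p',q'}$. So $X'_{p',q'}$ and $Y'_{p',q'}$ are contained in the images of $X'_{p,q}$ and $Y'_{p,q}$, and the same holds without the primes on $X$ and $Y$. In particular, if $\phi(p',q')=\phi(p,q)$, then the natural maps are injective on $X_{p,q}$ and on $Y_{p,q}$.

\smallskip
\emph{Step 4: Gluing.}
Colour each pair $q<p$ by $\phi(p,q)$. Suppose that $r$ exceeds a suitable Ramsey number, which depends only on $s$ and $\dim V$. Then there are $q_1<p_1<q_2<p_2$ with
\[
 \phi(p_1,q_1)=\phi(p_2,q_1)=\phi(p_2,q_2).
\]
Hence $X=X_{p_1,q_1}\subset N_{p_1}$ injects into $N_{p_2}$, and $Y=Y_{p_2,q_2}\subset L_{q_2}$ injects into $L_{q_1}$.

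The components of $\xi^{p_2,q_1}$ have their left supports in the image of $X'_{p_1,q_1}$, and their right supports in the image of $Y'_{p_2,q_2}$. We can therefore lift $\xi^{p_2,q_1}$ to an element $\xi$ with
\[
 \xi_n\in X'_{p_1,q_1}\otimes_\K Y'_{p_2,q_2}\subset N_{p_1}\otimes_\K L_{q_2},\qquad \xi_n=0\ \text{ for } n>s .
\]
By the choice of $V$, all components of $\rho(\xi)$ and of $\tau_{p_1,q_2}$ lie in $X\otimes_\K Y$. Both elements map to $\tau_{p_2,q_1}$, and $X\otimes_\K Y$ injects into $N_{p_2}\otimes_\K L_{q_1}$. Thus $\tau_{p_1,q_2}=\rho(\xi)$. Since $p_1<q_2$, this contradicts Step 2. So $r$ is bounded, as claimed.
\end{proof}

\section{A finitely generated algebra with an expanding presentation}\label{sec:construction}

We return to a prime field $k$. We will glue copies of one skew field $H$ along a line. Each gluing makes one more element a polynomial in the generators of the copies.

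\subsection{The building block}

Let $U$ be the free skew field on $\{y_m,z_m:m\in\Z\}$, and let $\gamma$ be its automorphism that raises all indices by one. Let $H$ be the quotient skew field of $U[x^{\pm1};\gamma]$. With $y=y_0$ and $z=z_0$ we have
\[
 y_m=x^myx^{-m},\qquad z_m=x^mzx^{-m}.
\]
The skew field $H$ is countable and generated by $x,y,z$. It is absolute by Lemma~\ref{lem:absolute}.

\begin{lemma}\label{lem:H}
Let $M$ be an $H$-bimodule and $m_x,m_y,m_z\in M$. There is a unique derivation $H\to M$ with $\nu\mapsto m_\nu$ for $\nu=x,y,z$.
\end{lemma}

\begin{proof}
Put $\tilde\nu=(\nu,m_\nu)\in H\ltimes M$. The rules $y_m\mapsto\tilde x^m\tilde y\tilde x^{-m}$ and $z_m\mapsto\tilde x^m\tilde z\tilde x^{-m}$ define a homomorphism $\varphi\colon U\to H\ltimes M$. We have $\varphi(\gamma u)=\tilde x\varphi(u)\tilde x^{-1}$ on the generators, and hence on $U$. So $\varphi$ extends to $U[x^{\pm1};\gamma]$, and then to $H$. Uniqueness is clear.
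\end{proof}

For a finite set $Y\subset\{y_m:m\in\Z\}$ put
\[
 w(Y)=\sum_{g\in Y}gzg\in k\langle x^{\pm1},y,z\rangle .
\]
Let $\partial$ be the derivation with $\partial\nu=e_\nu$, with values in a free bimodule whose basis includes $e_x,e_y,e_z$. The elements $\partial y_m$ do not involve $e_z$. Therefore
\begin{equation}\label{eq:fox}
 \text{the $e_z$-component of }\partial w(Y)\text{ is }\sum_{g\in Y}g\,e_z\,g .
\end{equation}

\subsection{A chain of skew fields}

We construct countable absolute skew fields $D_I$, indexed by the finite intervals $I\subset\Z$. They come with inclusions $D_I\subset D_J$ for $I\subset J$, and with isomorphisms $\sigma\colon D_I\to D_{I+1}$ compatible with these. We start from $D_\emptyset=k$ and $D_{\{0\}}=H$. Each $D_I$ will be generated by the copies $\sigma^iH$ with $i\in I$.

At stage $n\geq1$ the skew fields $D_I$ with $|I|\leq n$ are known, and we make two choices.

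First we choose $a_n\in D_{[1,n-1]}$. By the usual bookkeeping we arrange that every element of $\bigcup_mD_{[1,m]}$ is eventually chosen. There is a formula
\begin{equation}\label{eq:lambda}
 \delta(a_n)=\sum_{l=1}^{s_n}b_l\,\delta(\sigma^{i_l}\nu_l)\,c_l ,
\end{equation}
with $b_l,c_l\in D_{[1,n-1]}$, $\nu_l\in\{x,y,z\}$ and $1\leq i_l\leq n-1$, which is valid for all derivations $\delta$ of $D_{[1,n-1]}$. Indeed, the elements that admit such a formula form a skew subfield containing the generators. We fix one such formula.

Second, we choose subsets $Y_n^+,Y_n^-\subset\{y_m:m\in\Z\}$, disjoint from each other and from all earlier ones, with
\begin{equation}\label{eq:size}
 |Y_n^+|=|Y_n^-|=s_n+n+2 .
\end{equation}
We put $w_n^\pm=w(Y_n^\pm)$. The relation to be imposed in $D_{[0,n]}$ is
\begin{equation}\label{eq:relation}
 \sigma^n(w_n^+)=w_n^-+a_n .
\end{equation}

We need to keep track of derivations. An \emph{assignment} on $I$ is a family $m=(m_{\nu,i})$ of elements of a $D_I$-bimodule, indexed by $\nu\in\{x,y,z\}$ and $i\in I$. By Lemma~\ref{lem:H}, it determines for each $i\in I$ a derivation of $\sigma^iH$ with $\sigma^i\nu\mapsto m_{\nu,i}$. For $u\in H$, let $m_i(u)$ be the value of this derivation at $\sigma^iu$. Differentiating the translates of \eqref{eq:relation} leads to the equations
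\begin{equation}\tag{$\mathrm E_{i,n}$}
 m_{i+n}(w_n^+)-m_i(w_n^-)=\sum_{l=1}^{s_n}\sigma^i(b_l)\,m_{\nu_l,\,i+i_l}\,\sigma^i(c_l),
\end{equation}
with the data of \eqref{eq:lambda}. Note that the right-hand side only involves indices strictly between $i$ and $i+n$.

\begin{proposition}\label{pro:chain}
The skew fields $D_I$ can be constructed so that \eqref{eq:relation} holds for all $n\geq1$ and the following is true. An assignment $m$ on $I$ comes from a derivation $\delta$ of $D_I$, in the sense that $\delta(\sigma^i\nu)=m_{\nu,i}$, if and only if it satisfies $(\mathrm E_{i,j})$ whenever $[i,i+j]\subset I$.
\end{proposition}

\begin{proof}
For $|I|=1$ this is Lemma~\ref{lem:H}. Assume that the construction has been carried out for $|I|\leq n$. Put
\[
 E^-=D_{[0,n-1]},\qquad E^+=D_{[1,n]},\qquad C=D_{[1,n-1]},
\]
and consider $u^-=w_n^-+a_n\in E^-$ and $u^+=\sigma^n(w_n^+)\in E^+$.

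We check that Lemma~\ref{lem:free-element} applies to $u^-$. Let $F$ be the free $E^-$-bimodule on $e_x,e_y,e_z$. Apply Proposition~\ref{pro:rank} with $\K=k$ and $N=L=E^-$. Together with \eqref{eq:fox} and \eqref{eq:size}, it shows that $\partial w_1^-,\dots,\partial w_n^-$ freely generate a sub-bimodule of $F$. Let $M$ be the quotient of $F$ by the sub-bimodule generated by the $\partial w_j^-$ with $j<n$.

Define an assignment on $[0,n-1]$ with values in $M$ by letting $m_{\nu,0}$ be the class of $e_\nu$, and $m_{\nu,i}=0$ for $i\geq1$. The equations $(\mathrm E_{i,j})$ with $i\geq1$ hold trivially. For $j<n$, the equation $(\mathrm E_{0,j})$ says that $\partial w_j^-$ vanishes in $M$, which is true. By induction we obtain a derivation $\delta\colon E^-\to M$, and it vanishes on $C$. The element $\delta(u^-)$ is the class of $\partial w_n^-$, so it freely generates a sub-bimodule of $M$, as required.

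The same argument applies to $u^+$, with the index $n$ in place of $0$ and with $w_j^+$ in place of $w_j^-$. So we have two embeddings of $G=C\circ k(w)$ over $C$, one into $E^-$ with $w\mapsto u^-$, and one into $E^+$ with $w\mapsto u^+$. Define
\[
 D_{[0,n]}=E^-\circ_GE^+ .
\]
This skew field is countable, it is absolute by Lemma~\ref{lem:absolute}, and it satisfies \eqref{eq:relation}. The inclusions of $E^-$ and $E^+$ agree on $C$. For the other intervals with $n+1$ elements we take translated copies of $D_{[0,n]}$ and of these inclusions.

It remains to describe the derivations of $D_{[0,n]}$. The equations are necessary by \eqref{eq:lambda} and \eqref{eq:relation}. Conversely, let $m$ satisfy them. By induction it gives derivations $\delta^\pm$ of $E^\pm$. They agree on $C$, because they agree on its generators. The equation $(\mathrm E_{0,n})$ says that $\delta^+(u^+)=\delta^-(u^-)$. Hence they agree on $G$. They therefore define a derivation of $E^-*_GE^+$, and this extends to its universal localization $D_{[0,n]}$.
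\end{proof}

Let $D=\bigcup_ID_I$. This is an absolute skew field with an automorphism $\sigma$. Its derivations correspond to the assignments on $\Z$ that satisfy all the equations $(\mathrm E_{i,n})$.

\subsection{The algebra over the prime field}

Put
\[
 \cB=D[t^{\pm1};\sigma],\qquad\text{where } tut^{-1}=\sigma(u)\text{ for }u\in D .
\]

\begin{proposition}\label{pro:B}
The $k$-algebra $\cB$ is generated by $x^{\pm1},y,z,t^{\pm1}$, and $\Omega_\cB$ has an expanding presentation.
\end{proposition}

\begin{proof}
The subalgebra generated by these elements contains $w_n^\pm$. By \eqref{eq:relation} it contains $a_n=t^nw_n^+t^{-n}-w_n^-$. Every element of $D$ has the form $t^ia_nt^{-i}$, so the subalgebra is all of $\cB$.

Next we find the derivations of $\cB$. Let $M$ be a $\cB$-bimodule, and let $m_x,m_y,m_z,m_t\in M$. In $\cB\ltimes M$ put $\tilde t=(t,m_t)$, and write $\tilde t^{\,i}=(t^i,\mu_it^i)$. The elements $\mu_i$ lie in the sub-bimodule generated by $m_t$. Define an assignment on $\Z$ by
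\[
 (\sigma^i\nu,\,m_{\nu,i})=\tilde t^{\,i}(\nu,m_\nu)\tilde t^{\,-i}.
\]
Then
\begin{equation}\label{eq:transport}
 m_{\nu,\,l+i}=t^i\,m_{\nu,l}\,t^{-i}+[\mu_i,\sigma^{l+i}\nu]\qquad(i,l\in\Z).
\end{equation}

A derivation of $\cB$ with the four given values must induce this assignment. Conversely, suppose that the assignment satisfies all the equations $(\mathrm E_{i,n})$. It then defines a homomorphism $\varphi\colon D\to\cB\ltimes M$. We have $\varphi(\sigma u)=\tilde t\varphi(u)\tilde t^{-1}$ on the generators of $D$, and hence on $D$. So $\varphi$ extends to $\cB$ with $t\mapsto\tilde t$.

The equations are linear in the assignment, and they are satisfied by the inner derivation $[\mu_i,\cdot\,]$. So \eqref{eq:transport} shows that $(\mathrm E_{i,n})$ is the conjugate of $(\mathrm E_{0,n})$ by $t^i$. Thus the four values come from a derivation, necessarily unique, if and only if $(\mathrm E_{0,n})$ holds for all $n\geq1$.

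Now let $P_0$ be the free $\cB$-bimodule on $e_x,e_y,e_z,e_t$. Take $M=P_0$ and $m_\nu=e_\nu$, and define $\rho(f_n)$ to be the difference of the two sides of $(\mathrm E_{0,n})$. By what we have just shown, this gives a presentation \eqref{eq:presentation} of $\Omega_\cB$. By \eqref{eq:fox} and \eqref{eq:transport}, the $e_z$-component of $\rho(f_n)$ is
\[
 \sum_{g\in Y_n^+}t^ng\,e_z\,gt^{-n}-\sum_{g\in Y_n^-}g\,e_z\,g-\kappa_n ,
\]
where $\kappa_n$ is a sum of at most $s_n$ terms $b\,e_zc$.

Let $\K$, $N$, $L$ and $\xi$ be as in Definition~\ref{def:expanding}. The tensors $\eta_n^+=\xi_n\langle t^n,t^{-n}\rangle$ and $\eta_n^-=-\xi_n$ have the same rank as $\xi_n$. The $z$-component of $\rho_{N,L}(\xi)$ differs from
\[
 \sum_n\Big(\sum_{g\in Y_n^+}\eta_n^+\langle g,g\rangle+\sum_{g\in Y_n^-}\eta_n^-\langle g,g\rangle\Big)
\]
by a tensor of rank at most $\sum_ns_n\rk\xi_n$. Proposition~\ref{pro:rank} and \eqref{eq:size} give
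\[
 \rk\big(\rho_{N,L}(\xi)_z\big)\geq\sum_n\big(2(s_n+n)-s_n\big)\rk\xi_n\geq\sum_nn\rk\xi_n .
\]
Hence the presentation is expanding.
\end{proof}

\section{Non-amenable Noetherian algebras}\label{sec:main}

Let $\K$ be any field, with prime field $k$, and put $\cA=\cB_\K$. For a field extension $\K'/\K$ we have $\cA\otimes_\K\K'=\cB_{\K'}$. So the following result includes the assertion about field extensions in Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
The $\K$-algebra $\cA$ is generated by six elements, and it is a simple hereditary Noetherian domain. Every finite-dimensional subspace $W$ of a left $\cA$-module satisfies
\begin{equation}\label{eq:doubling}
 \dim(W+yW+zW)\geq2\dim W ,
\end{equation}
and the analogous inequality holds for right modules.
\end{theorem}

\begin{proof}
Finite generation is part of Proposition~\ref{pro:B}. That proposition and Lemma~\ref{lem:absolute}(2) verify the hypotheses of Theorem~\ref{thm:criterion}, so $\cA$ is a hereditary Noetherian domain. It contains $U_\K$, and $y,z$ are two of the free generators of $U$. So \eqref{eq:doubling} follows from Proposition~\ref{pro:doubling}.

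A nonzero proper ideal stays nonzero and proper under field extension. To prove simplicity we may therefore assume that $\K$ is uncountable and algebraically closed. If $J$ is a nonzero proper ideal, then $\cA/J$ is Artinian by Theorem~\ref{thm:criterion}. So it has a quotient $M_r(\Delta)$, where $\Delta$ is a division algebra of countable dimension over $\K$. For $u\in\Delta\setminus\K$, the elements $(u-\lambda)^{-1}$ with $\lambda\in\K$ would be linearly independent. Hence $\Delta=\K$. Thus $\cA$ has a nonzero finite-dimensional module, which contradicts \eqref{eq:doubling}.
\end{proof}

\begin{corollary}\label{cor:paradox}
No left or right $\cA$-module is amenable. In particular, $\cA$ is neither left nor right algebraically amenable, and every basis of $\cA$ has a paradoxical decomposition in the sense of \cite[Definition~4.1]{ALLW}.
\end{corollary}

\begin{proof}
We have
\[
 \dim(W+yW+zW)\leq\dim(W+yW)+\dim(W+zW)-\dim W .
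\]
By \eqref{eq:doubling}, one of $W+yW$ and $W+zW$ has dimension at least $\frac32\dim W$. The last assertion follows from \cite[Proposition~4.4]{ALLW}.
\end{proof}

\begin{corollary}\label{cor:tensor}
The algebra $\cA^e=\cA\otimes_\K\cA^{\mathrm{op}}$ contains a free left ideal of infinite rank.
\end{corollary}

\begin{proof}
Take $N=\cA$ and the two generators $y,z$ in \eqref{eq:injection}, and apply the exact functor $-\otimes_U\cB$. Since $\cA\otimes\cB=\cA\otimes_\K\cA$, we obtain an injective bimodule map $(\cA\otimes_\K\cA)^2\to\cA\otimes_\K\cA$. So there are $u,v\in\cA^e$ that freely generate a left ideal. The elements $uv^j$ with $j\geq0$ then freely generate a left ideal as well.
\end{proof}

\begin{remark}
The constant $2$ in \eqref{eq:doubling} is optimal as soon as $\K$ contains an element $\lambda$ that is transcendental over $k$. The element $y-\lambda$ lies in the kernel of a homomorphism $k(y)\otimes\K\to\K$, and $\cA$ is free as a right module over $k(y)\otimes\K$. Hence $\cA/\cA(y-\lambda)\neq0$. The class of $1$ spans a line $W$ with $yW\subset W$, and so $\dim(W+yW+zW)\leq2$.
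\end{remark}

\begin{remark}
The algebra $\cA$ is not finitely presented. Otherwise its bimodule of differentials would be finitely presented, whereas the kernel of its presentation by the four generators $e_\nu$ is free of infinite rank. Our method does not decide whether a finitely presented Noetherian $\C$-algebra can be non-amenable.
\end{remark}

\end{document}
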